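\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmi}{Theorem}
\renewcommand{\thethmi}{\Alph{thmi}}
\newtheorem{cori}[thmi]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cons}[thm]{Construction}
\newtheorem{prob}[thmi]{Problem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{Cubulating hyperbolic groups with cyclonormal free hierarchies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a word-hyperbolic group with a hierarchy of directed splittings over finite-rank free groups. Suppose that the vertex groups are hyperbolic, that each edge group is quasiconvex in the adjacent vertex groups, and that at each vertex the incoming and the outgoing edge groups form two cyclonormal collections. We show that $G$ is cocompactly cubulated. The edge groups may be distorted in $G$.
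\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
We prove a combination theorem for cubulations in which the edge groups are allowed to be distorted:

\begin{thmi}\label{thmi:main}
Let $G$ be a word-hyperbolic group with a cyclonormal free hierarchy. Then $G$ is virtually compact special, and it has a free cocompact action on a CAT(0) cube complex.
\end{thmi}

The terminology is as follows. Direct the edges of a finite graph of groups, and hence those of its Bass--Serre tree. Two distinct edges of the tree are \emph{siblings} if they have the same initial vertex or the same terminal vertex. The splitting is \emph{cyclonormal} if the stabilizers of any two siblings have cyclic (possibly trivial) intersection. For an HNN extension $H*_{A^t=B}$, this means that $A$ and $B$ are each cyclonormal in $H$: the group $A\cap A^h$ is cyclic for $h\in H-A$, and likewise for $B$. Nothing is required of the groups $A\cap B^h$. The groups with a \emph{cyclonormal free hierarchy} form the smallest class that contains the trivial group, and contains each hyperbolic group having a cyclonormal splitting whose vertex groups are in the class and whose edge groups are free of finite rank and quasiconvex in the adjacent vertex groups.

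The combination theorems of Hsu--Wise~\cite{HsuWise} and Wise~\cite{WiseBook} require the edge groups to be quasiconvex in $G$, and Wise asked what happens for more general hierarchies~\cite[Prob.~13.15]{WiseICM}. The basic example with a distorted edge group is a hyperbolic free-by-cyclic group, the subject of the work of Hagen--Wise~\cite{HWgeneral,HWirreducible}. There $A=B=H$, and the tree has no siblings at all. Theorem~\ref{thmi:main} also gives:

\begin{cori}\label{cori:examples}
A word-hyperbolic group $G$ is cocompactly cubulated and virtually compact special in each of the following cases:
\begin{enumerate}
\item $G=F*_{A^t=B}$, where $F$ is free of finite rank and $A,B$ are finitely generated cyclonormal subgroups, for instance malnormal ones;
\item $G$ maps onto $\Z$ with locally free kernel;
\item $G$ is a torsion-free one-relator group.
\end{enumerate}
\end{cori}

These groups are therefore $\Z$-linear, with separable quasiconvex subgroups~\cite{HaglundWise}. In case~(2) the second $L^2$-Betti number vanishes~\cite[Thm.~6.6]{Gaboriau}, so $G$ is virtually free-by-cyclic by~\cite{KielakLinton}. Case~(1) places no restriction on the Euler characteristic.

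Cases~(1) and~(2) appear to be new. Case~(2) was previously obtained for free kernels~\cite{HWgeneral,LintonEmbedding} and for ascending HNN extensions of finite-rank free groups. The latter were the subject of a problem in~\cite{HWgeneral}, and were treated by OpenAI in~\cite{OpenAI}. Case~(3) is the main theorem of~\cite{OpenAI}, which is the closest earlier result. Its proof uses Dehn filling and $L^2$-acyclicity to reduce to the free-by-cyclic case. Our proof uses no result of~\cite{HWgeneral,HWirreducible,LintonEmbedding,OpenAI}. This independence is deliberate, since there is a step in~\cite{HWgeneral} that we were unable to confirm; see Remark~\ref{rem:HW}.

We build walls by cutting edge spaces along walls of the vertex spaces and rejoining them crosswise. This operation goes back to Cooper--Long--Reid~\cite{CLR}. It was used for fibered $3$-manifolds in~\cite{Masters,Dufour}, and then by Hagen--Wise, from whom we borrow the word \emph{tunnel}. The new ingredient is that the parts are joined at random. A path from $x$ to $y$ in a random wall is confined to a ladder like those of Mitra~\cite{Mitra}, where it follows a doubly substochastic Markov chain. Flaring, in the sense of~\cite{BestvinaFeighn}, makes the ladder nonamenable away from the geodesic $[x,y]$. A spectral gap, as in~\cite{Kesten,Dodziuk}, then shows that long paths with nearby endpoints are exponentially unlikely, and the Lov\'asz local lemma excludes all of them at once. As in~\cite{DKM}, we finish with a theorem of Groves--Manning~\cite{GrovesManning}, which rests on~\cite{Agol,WiseBook}.

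Freeness of the edge groups is what allows random joining. For this reason we do not settle the following question, which motivated this work:

\begin{prob}
Is every hyperbolic group of cohomological dimension $2$ with vanishing second $L^2$-Betti number virtually compact special?
\end{prob}

\subsection*{Summary of the paper}
Section~\ref{sec:spaces} sets up trees of spaces and the inductive hypothesis, which says that every line collapsed by the Cannon--Thurston map is cut by a quasiconvex free wall. Section~\ref{sec:pieces} describes the pieces from which walls are assembled. The main estimate is Proposition~\ref{prop:green}, proved in Section~\ref{sec:counting}. In Section~\ref{sec:walls} we use it to produce quasiconvex walls, and in Section~\ref{sec:cutting} we show that these walls carry the inductive hypothesis up the hierarchy. Theorem~\ref{thmi:main} and Corollary~\ref{cori:examples} are proved in Section~\ref{sec:cubulating}.

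\section{Trees of spaces}\label{sec:spaces}
Fix a group $\Gamma$ with a cyclonormal free hierarchy, and a nontrivial group $G$ in this hierarchy, possibly $\Gamma$ itself. All groups in the hierarchy are torsion-free and hyperbolic. Let $T$ be the Bass--Serre tree of $G$, with stabilizers $G_v$ and $G_e$. An edge $e$ runs from $e^-$ to $e^+$. We say that it lies \emph{above} $e^-$ and \emph{below} $e^+$, so siblings at $v$ lie on the same side of $v$.

Choose bases of the edge groups, and finite generating sets of the vertex groups containing the images of these bases. Let $X$ be the $1$-skeleton of the resulting tree of spaces. It contains a Cayley graph $X_v$ of each $G_v$. For each $e$ there is a Cayley tree $Y_e$ of $G_e$, with embeddings $y\mapsto y^\pm$ in $X_{e^\pm}$, and we regard $Y_e$ as a subgraph of either vertex space. The remaining edges of $X$ are the \emph{rungs}, one from $y^-$ to $y^+$ for each vertex $y$ of each $Y_e$. The group $G$ acts freely and cocompactly on $X$.

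The letter $\ep$ always denotes an oriented edge of some $Y_e$, and $\bar\ep$ is its reverse. Let $\square_\ep$ be the $4$-cycle formed by the two copies of $\ep$ and two rungs, oriented to run up the rung at the initial vertex of $\ep$. These squares and the cycles in vertex spaces generate $H_1(X)$.

Let $d$ and $d_v$ be the metrics of $X$ and $X_v$. Fix a $G$-equivariant map $X^0\to G\le\Gamma$, and let $d_\Gamma$ be the pullback of a word metric on $\Gamma$. Distances to $\ep$ are measured from a vertex of $\square_\ep$, chosen equivariantly and independently of the orientation.

\begin{rem}[Overlaps of siblings]\label{rem:overlap}
For each $s$ there exists $s'$ with the following property. For siblings $e,e'$ at $v$, the set of points of $X_v$ within $s$ of both $Y_e$ and $Y_{e'}$ has diameter at most $s'$ if $G_e\cap G_{e'}=1$, and otherwise lies within $s'$ of an axis of $G_e\cap G_{e'}$. Indeed, $G_e\cap G_{e'}$ acts cocompactly on this set, which is nonempty for only finitely many orbits of pairs. If $G_e\cap G_{e'}\neq1$, then both trees pass uniformly close to the axis, so such pairs fall into finitely many $G$-orbits.
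\end{rem}

\subsection{Projections}
For a vertex $x\in X_v$ and an edge $e$ at $v$, choose equivariantly a $d_v$-nearest vertex $\pi_e(x)\in Y_e$. Composing these maps along geodesics of $T$ defines $\pi_e:X^0\to Y_e$ and $\pi_v:X^0\to X_v$ for all $e$ and $v$. The map $\pi_v$ is the identity on $X_v$, and $\pi_e=\pi_e\circ\pi_v$ when $e$ is incident to $v$.

By Mitra's theorem~\cite{Mitra}, the inclusion of a vertex space in a hyperbolic tree of hyperbolic spaces with quasi-isometrically embedded edge spaces extends continuously to the Gromov compactifications. Composing these extensions gives one for the inclusion in $\Gamma$ of each group of the hierarchy.

\begin{lem}\label{lem:continuity}
If $\pi_v(x_n)\to\zeta\in\partial X_v$, then $x_n$ converges to the image of $\zeta$ in $\partial X$.
\end{lem}

\begin{proof}
It suffices to bound $d(p,\pi_vx)$ in terms of $s$ when a geodesic $[x,\pi_vx]$ of $X$ passes within $s$ of $p\in X_v$. Let $v=v_0,\dots,v_k$ be the geodesic of $T$ with $x\in X_{v_k}$, and let $e_i$ join $v_{i-1}$ to $v_i$. Let $\gamma_i$ be a geodesic of $X$ from $\pi_{v_i}x$ to $\pi_{e_i}x\in X_{v_i}$.

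By Mitra's theorem there is a function $F$ such that, if a geodesic of $X$ with endpoints in $X_u$ passes within $t$ of $q\in X_u$, then a geodesic of $X_u$ with the same endpoints passes within $F(t)$ of $q$. Since $\pi_{e_i}x$ is a nearest point, we get
\begin{equation}\label{eq:mitra}
q\in Y_{e_i}\text{ and }d(q,\gamma_i)\le t\quad\Longrightarrow\quad d(q,\pi_{e_i}x)\le2F(t).
\end{equation}
Taking $t=0$ shows that $d(p,\gamma_i)\ge i-1-2F(0)$. On the other hand, group the $\gamma_i$ into blocks with $2^j\le i<2^{j+1}$. Thinness of triangles shows that each point of $[x,\pi_vx]$ lies within $C\log(i+1)$ of some $\gamma_i$, for a uniform $C$. So there is an $i$ for which both $i$ and $d(p,\gamma_i)$ are bounded in terms of $s$. As $Y_{e_i}$ separates $p$ from the start of $\gamma_i$, \eqref{eq:mitra} bounds $d(p,\pi_{e_i}x)$. Finally, $\pi_vx$ is the image of $\pi_{e_i}x$ under $\pi_v$, so equivariance and local finiteness bound $d(p,\pi_vx)$.
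\end{proof}

\subsection{Leaves and central vertices}
Let $H$ be a group in the hierarchy, acting freely and cocompactly on a connected graph. A \emph{leaf} of $H$ is a bi-infinite geodesic whose ends have the same image in $\partial\Gamma$. We use the same word for lines in the trees $Y_e$. The set of leaves is closed and $H$-invariant.

\begin{lem}\label{lem:leaf}
Segments of leaves that are quasigeodesic in $\Gamma$, with given constants, have bounded length. In particular, if $Q\le H$ is quasiconvex in $\Gamma$ and $s\ge0$, then leaves meet the $s$-neighborhoods of translates of a $Q$-orbit in sets of bounded diameter.
\end{lem}

\begin{proof}
Otherwise a limit of translates would be a leaf that is quasigeodesic in $\Gamma$.
\end{proof}

A vertex $p\in X$ is \emph{$r$-central} for $x,y\in X^0$ if it lies within $r$ of a geodesic from $x$ to $y$ both in $X$ and in $\Gamma$.

\begin{lem}\label{lem:central}\leavevmode
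\begin{enumerate}
\item Suppose that $\pi_vx_n$ and $\pi_vy_n$ converge to points of $\partial X_v$ with distinct images in $\partial\Gamma$. Then for each vertex $p$ there exists $r$ such that $p$ is $r$-central for all the pairs $x_n,y_n$.
\item For each $r$ there exists $C$ such that $x,y$ have at most $C(d_\Gamma(x,y)+1)$ $r$-central vertices, and at most $C$ if $x,y$ lie on a leaf of $G$ in $X$.
\end{enumerate}
\end{lem}

\begin{proof}
In~(1), Lemma~\ref{lem:continuity} shows that $x_n$ and $y_n$ have distinct limits in $\partial X$ and in $\partial\Gamma$. The first bound in~(2) holds because $X^0\to\Gamma$ is boundedly finite-to-one. If the second failed, there would be $r$-central vertices arbitrarily far from both $x$ and $y$. Translating these into a finite set and taking a limit gives a leaf whose ends are distinct in $\partial\Gamma$.
\end{proof}

\subsection{The inductive hypothesis}
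\begin{defn}[Wall, enough walls]
A \emph{wall} of $H$ is a pair $(Q,\chi)$, where $Q\le H$ is free of finite rank and quasiconvex in $\Gamma$, and $\chi$ is a $Q$-invariant coloring of the vertices by $\{0,1\}$ with finitely many $Q$-orbits of bichromatic edges. By Lemma~\ref{lem:leaf}, each end of a leaf has a well-defined color. The wall \emph{cuts} the leaf if these colors differ. We say that $H$ \emph{has enough walls} if each leaf of $H$ is cut by a wall. This does not depend on the choice of graph.
\end{defn}

The trivial group has enough walls. \textbf{In Sections~\ref{sec:pieces}--\ref{sec:cutting} we assume that each $G_v$ has enough walls.}

\section{Tunnels, pieces, shadows}\label{sec:pieces}
\subsection{Tunnels}
A wall $(Q,\chi)$ in $X_v$ \emph{crosses} an edge $e$ at $v$ if $\chi$ is nonconstant on $Y_e$. It is a \emph{tunnel} if $Q$ contains a finite-index subgroup of $G_e\cap G_{e'}$ whenever it crosses siblings $e,e'$ at $v$.

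\begin{lem}\label{lem:tunnels}
Each leaf $\ell$ of $G_v$ is cut by a tunnel.
\end{lem}

\begin{proof}
Let $(Q_0,\chi_0)$ cut $\ell$, and fix a vertex $o\in X_v$. Suppose that $\chi_0$ crosses siblings $e,e'$ with $G_e\cap G_{e'}\ne1$. Both trees come uniformly close to $Q_0o$ and to the axis of $G_e\cap G_{e'}$, so both follow a shortest path between these sets. By Remark~\ref{rem:overlap}, this path has bounded length. Hence there are finitely many $Q_0$-orbits of such pairs. Take the maximal cyclic subgroups of $G_v$ containing the groups $G_e\cap G_{e'}$, and discard those meeting $Q_0$ nontrivially. Let $a_1,\dots,a_s$ generate representatives of the $Q_0$-conjugacy classes of the rest.

\textbf{Enlarging the wall:} The points $qa_i^{\pm\infty}$, for $q\in Q_0$, are distinct and lie outside $\partial Q_0$, both in $\partial G_v$ and in $\partial\Gamma$. The local-to-global principle for quasigeodesics therefore shows that, for large $k$, the group $Q_1=\langle Q_0,a_1^k,\dots,a_s^k\rangle$ is the free product of the listed factors and is quasiconvex in $\Gamma$. Call the $Q_1$-translates of $Q_0o$ \emph{plates}, and those of the geodesics $[o,a_i^ko]$ \emph{connectors}. They are joined in the pattern of a tree. Paths that follow this tree and cross plates geodesically are quasigeodesics in $X_v$, with constants independent of $k$.

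The plate $qQ_0o$ carries the coloring $q\chi_0$. Let $\chi$ be a coloring with $\delta\chi=\sum_{q\in Q_1/Q_0}q\,\delta\chi_0$ modulo $2$, and let $Q\le Q_1$ be its stabilizer, which has index at most $2$. For large $k$, Lemma~\ref{lem:leaf} prevents $\ell$ from following a connector. So $\ell$ meets bichromatic edges of no plate other than $Q_0o$, and $(Q,\chi)$ cuts $\ell$.

\textbf{The tunnel property:} For large $k$, an edge tree that follows half of a connector follows the whole corresponding axis. Finitely many edge trees follow the axis of $a_i$, and we choose $k$ so that $a_i^k$ stabilizes each of the corresponding edges of $T$. Hence, if $Y_e$ follows half of a connector, then the plate at one end crosses $e$ if and only if the plate at the other end does.

Suppose that $\chi$ crosses siblings $e,e'$ with $G_e\cap G_{e'}\ne1$. Take a point on the axis of this group and a nearest point $p$ on the union of plates and connectors. Let $\Pi$ be the plate containing $p$, or the plate at the nearer end of the connector containing $p$. Some plate crosses $e$, and $Y_e$ passes near $p$ by quasiconvexity. So $Y_e$ follows at least half of each connector between that plate and $\Pi$, whence $\Pi$ crosses $e$. Likewise $\Pi$ crosses $e'$. By the choice of the $a_i$, a finite-index subgroup of $G_e\cap G_{e'}$ lies in $Q$.
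\end{proof}

The leaves through a given vertex form a compact set, and being cut by a given wall is an open condition. So we can fix finitely many tunnels whose $G$-translates cut all leaves of all vertex spaces. From now on, \emph{tunnel} means one of these translates, the translates of $(Q,\chi)$ being indexed by $G/Q$. For each tunnel in $X_v$, choose equivariantly a \emph{core}: a connected $Q$-cocompact subgraph $K\subset X_v$ containing all bichromatic edges. It is quasiconvex.

\subsection{Pieces}
Let $D$ be a large constant, to be fixed in Lemma~\ref{lem:shadows}. In this section, $c$ denotes various constants independent of $D$. For each edge $e$ crossed by a tunnel, the \emph{collar} $Z_e$ is the smallest subtree of $Y_e$ containing all its vertices within $d_v$-distance $D$ of $K$. It lies within $D+c$ of $K$. An oriented edge of $Y_e$ is \emph{outgoing} if its initial vertex is in $Z_e$ and its terminal vertex is not. An outgoing edge is monochromatic, and its distance from $K$ is within $c$ of $D$.

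\begin{defn}[Piece]
Each vertex $y\in Y_e$ determines a \emph{vertex piece}. Its only \emph{active vertex} is $y$, and its \emph{exits} are the edges of $Y_e$ starting at $y$.

Each tunnel $(Q,\chi)$ in $X_v$ determines two \emph{tunnel pieces}, one for each $u\in\{\chi,1-\chi\}$. A vertex $y$ of a collar $Z_e$ is \emph{active} if $e$ is above $v$ and $u(y)=0$, or if $e$ is below $v$ and $u(y)=1$. The \emph{exits} are the outgoing edges starting at active vertices. Each outgoing edge is thus an exit of exactly one of the two pieces.

The \emph{support} $S_R$ of a piece $R$ consists of the points $y^\pm$ with $y$ active, together with the vertices of $K$ in the case of a tunnel piece. Let $z_R$ be the integral $1$-cochain equal to $1$ on the rungs at active vertices, to $\delta u$ on $X_v$ in the case of a tunnel piece, and to $0$ elsewhere.
\end{defn}

The cochain $z_R$ vanishes on cycles in vertex spaces, and the definitions give
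\begin{equation}\label{eq:square}
z_R(\square_\ep)=\begin{cases}1&\text{if $\ep$ is an exit of $R$,}\\-1&\text{if $\bar\ep$ is an exit of $R$,}\\0&\text{otherwise.}\end{cases}
\end{equation}

Let $n(\ep)$ be the number of pieces having $\ep$ as an exit. It is positive and bounded, and $n(\ep)=n(\bar\ep)$. To see the equality, note that the finite graph $(Q\cap G_e)\backslash Z_e$ immerses in the rose $G_e\backslash Y_e$. So, for each basis element, as many of its vertices lack an outgoing edge with that label as lack an incoming one.

\subsection{Shadows and chains}
The \emph{shadow} $\Sh(\ep)$ of $\ep\subset Y_e$ is the set of $x\in X^0$ such that $\ep$ points toward $\pi_e(x)$. Thus $\Sh(\bar\ep)=X^0-\Sh(\ep)$.

\begin{lem}\label{lem:shadows}
For sufficiently large $D$, the following hold.
\begin{enumerate}
\item If $\ep$ is an outgoing edge of a tunnel in $X_v$ and $x\in\Sh(\ep)$, then $\ep$ lies within $D+c$ of each point of $K$ nearest to $\pi_vx$.
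\item If two outgoing edges of a tunnel in $X_v$ are distinct and their shadows meet, then they lie within $c$ of each other, have the same color, and lie in edge trees on opposite sides of $v$.
\item The shadows of the exits of a piece $R$ are disjoint from each other and from $S_R$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\ep\subset Y_e$ be outgoing and let $x\in\Sh(\ep)$. Start at a point of $K\cap Y_e$, follow $Y_e$ to $\pi_ex$, and continue geodesically to $\pi_vx$. This is a uniform quasigeodesic through $\ep$. Since $K$ is quasiconvex, any shortest path from $K$ to $\pi_vx$ passes within $c$ of $\ep$, at a time within $c$ of $D$. This proves~(1) and the distance bound in~(2). It also shows that $x\notin K$, and that if $x=y^\pm$ for a collar vertex $y$, then $y$ is within $c$ of $\ep$.

The shadow of $\ep$ is disjoint from the shadows of the other outgoing edges of $Z_e$, and contains no $y^\pm$ with $y\in Z_e$. So suppose that $y\in Z_{e'}$ lies within $c$ of $\ep$, where $e'\ne e$. Since both are far from $K$, they have the same color. We claim that $e,e'$ are not siblings. Both trees meet $K$ and pass near $\ep$, so both follow a shortest path from $\ep$ to $K$. If they were siblings, then for large $D$, Remark~\ref{rem:overlap} would place $\ep$ within $c$ of the axis of $G_e\cap G_{e'}\neq 1$. By the tunnel property, this axis lies within $c$ of $K$, a contradiction.

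This proves~(2). Vertices of the same color on opposite sides of $v$ are never active for the same piece, so~(3) follows for tunnel pieces. It is immediate for vertex pieces.
\end{proof}

Fix such a $D$.

\begin{defn}[Chain, weight]
A \emph{chain} of \emph{length} $m\geq1$ is a sequence $\alpha=(R_0,\ep_1,R_1,\dots,\ep_m,R_m)$ in which $\ep_i$ is an exit of the piece $R_{i-1}$, and $\bar\ep_i$ is an exit of the piece $R_i$, and $\ep_{i+1}\ne\bar\ep_i$. We write $|\alpha|=m$. The \emph{weight} of $\alpha$ is $w(\alpha)=\prod_in(\ep_i)^{-1}$.
\end{defn}

By Lemma~\ref{lem:shadows}.(3),
\begin{equation}\label{eq:nested}
\Sh(\ep_1)\supsetneq\dots\supsetneq\Sh(\ep_m),\qquad S_{R_i}\subset\Sh(\ep_i),\qquad S_{R_{i-1}}\cap\Sh(\ep_i)=\emptyset.
\end{equation}
In particular, the pieces of a chain have disjoint supports.

\begin{lem}[Long passages are central]\label{lem:passage}
There exist $B$ and $r$ with the following property. Let $R$ be a piece and let $x,y\in X^0$. Let $a$ be an exit of $R$ with $x\in\Sh(a)$, or let $a=x\in S_R$. Let $b$ be related to $y$ in the same way. If $d(a,b)>B$, then $a$ and $b$ are joined by a path within $B$ of $S_R$, all of whose vertices are $r$-central for $x,y$.
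\end{lem}

\begin{proof}
For large $B$, the piece $R$ comes from a tunnel $(Q,\chi)$ in some $X_v$. Let $k,k'\in K$ be nearest to $\pi_vx,\pi_vy$. They are uniformly close to $a,b$ by Lemma~\ref{lem:shadows}.(1). It suffices to find $r_0$ such that each vertex of $[k,k']\subset X_v$ at distance at least $r_0$ from its ends is $r_0$-central. If there is none, translate a sequence of offending vertices into a finite set using $Q$. Along a subsequence, $\pi_vx$ and $\pi_vy$ converge to distinct points of $\partial Q$. These remain distinct in $\partial\Gamma$, contradicting Lemma~\ref{lem:central}.(1).
\end{proof}

\section{Counting chains in ladders}\label{sec:counting}
For $x,y\in X^0$, let $\sigma_e=[\pi_ex,\pi_ey]\subset Y_e$, and let $\beta_v$ be a geodesic of $X_v$ from $\pi_vx$ to $\pi_vy$. The \emph{ladder} $L(x,y)$ is the set of forward-oriented edges of all the $\sigma_e$. Equivalently, $\ep\in L(x,y)$ if $x\notin\Sh(\ep)$ and $y\in\Sh(\ep)$. All constants in this section are independent of $x$ and $y$.

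Let $e$ be an edge at $v$. If $\sigma_e$ is longer than a uniform constant, it fellow-travels a subsegment of $\beta_v$. We then choose an increasing homeomorphism from $\sigma_e$ onto this subsegment, moving points by at most a uniform constant $c_1$. These maps give increasing partial homeomorphisms between the segments $\sigma_e$ of adjacent edges, which we call \emph{transport}.

Fix $s$ so that the following hold whenever $I$ is a segment of length $2s$ of a leaf in $Y_e$ and $v$ is an endpoint of $e$:
\begin{enumerate}
\item[(a)] $I$ enters and leaves the collar $Z_e$ of some tunnel in $X_v$, through edges of different colors;
\item[(b)] $I$ does not lie within $2c_1$ of $Y_{e'}$ for any sibling $e'$ of $e$ at $v$.
\end{enumerate}
Property~(a) holds for large $s$ by compactness, since tunnels cut all leaves. Property~(b) follows from Remark~\ref{rem:overlap} and Lemma~\ref{lem:leaf}. Next enlarge the constant $r$ of Lemma~\ref{lem:passage} so that:
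\begin{enumerate}
\item[(c)] if $\sigma_e$ extends for $r$ edges on both sides of $\ep$, and no vertex of $\square_\ep$ is $r$-central, then the $s$-neighborhood of $\ep$ in $\sigma_e$ lies in a leaf.
\end{enumerate}
If no $r$ worked, translates of the segments $\sigma_e$ would converge to a line that is not a leaf, contradicting Lemma~\ref{lem:central}.(1).

From now on \emph{central} means $r$-central, and $\ep$ is central if a vertex of $\square_\ep$ is. Let $\kappa(x,y)$ be the number of central vertices.

\begin{prop}\label{prop:green}
There exist $\lambda>1$ and $C$ such that, for all $x,y$ and all $\ep,\ep'\in L(x,y)$,
$$\sum_\alpha\lambda^{|\alpha|}w(\alpha)\le C^{\kappa(x,y)+1},$$
where $\alpha$ ranges over the chains with first edge $\ep$ and last edge $\ep'$.
\end{prop}

For $\ep,\ep'\in L=L(x,y)$, let $\mu(\ep,\ep')$ be the number of pieces having both $\bar\ep$ and $\ep'$ as exits. A piece has at most one exit whose shadow contains $y$, and at most one whose shadow contains $x$. Hence
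\begin{equation}\label{eq:stochastic}
\sum_{\ep'}\mu(\ep,\ep')\le n(\ep),\qquad\sum_{\ep'}\mu(\ep',\ep)\le n(\ep).
\end{equation}
Let $L_0$ be the set of non-central edges of $L$. Make $L_0$ the vertex set of a graph of bounded valence by joining $\ep$ and $\ep'$ when $\mu(\ep,\ep')>0$. Call $\ep\in L_0$ \emph{leaky} if one of the inequalities~\eqref{eq:stochastic} is strict when $\ep'$ ranges only over $L_0$. For $F\subset L_0$, let $\partial F$ consist of the elements of $F$ that are leaky or adjacent to $L_0-F$.

\begin{lem}[Ladders are nonamenable]\label{lem:isoperimetric}
There exists $C$ such that $|F|\le C|\partial F|$ for all finite $F\subset L_0$.
\end{lem}

\begin{proof}
Call $\ep\in F$ \emph{$\rho$-deep} if its distance from $\partial F$ in the graph $L_0$ exceeds $\rho$. Since the valence is bounded, it suffices to find a uniform $\rho$ such that at most half of $F$ is $\rho$-deep.

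\textbf{Moving horizontally:} If $\ep$ is not leaky, then every piece with exit $\bar\ep$ has an exit in $L_0$. Apply this, and the symmetric statement, to vertex pieces. We see that if $\ep\subset\sigma_e$ is $\rho$-deep, then $\sigma_e$ continues within $F$ for $\rho$ edges in both directions, and consecutive edges are adjacent in $L_0$. For $\rho\ge r$, property~(c) applies to $\ep$.

\textbf{Moving vertically:} Let $\ep\subset\sigma_e$ be $\rho$-deep with $\rho$ large, and let $v$ be either endpoint of $e$. By~(a), near $\ep$ the segment $\sigma_e$ enters a collar of a tunnel in $X_v$ through an edge $\ep_1$ and leaves through an edge $\ep_2$ of the other color. One of the two pieces of this tunnel has exit $\bar\ep_1$, and the other has exit $\ep_2$. As $\ep_1$ is not leaky, the first piece has an exit $\ep_3\in L_0$. Both $\Sh(\ep_2)$ and $\Sh(\ep_3)$ contain $y$. By Lemma~\ref{lem:shadows}.(2), $\ep_3$ lies in $\sigma_{e'}$ for an edge $e'$ on the other side of $v$. Moreover, $\ep_3$ lies within $\rho_0$ of $\ep$ and is $(\rho-\rho_0)$-deep, for a uniform $\rho_0$.

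In particular, $\sigma_{e'}$ extends far on both sides of $\ep_3$, so a segment of bounded length about $\ep$ can be transported into $\sigma_{e'}$. Iterating, we find the following for any given $l$ and $k$, once $\rho$ is large enough. The segment $I$ of length $2l$ centered on a $\rho$-deep edge can be transported $k$ steps upward and $k$ steps downward, and all its images consist of edges as deep as we wish.

\textbf{Disjointness:} By~(b) and~(c), no point of $\beta_v$ is the image of very deep points of both $\sigma_e$ and $\sigma_{e'}$, for siblings $e,e'$ at $v$. So each of these transports can be retraced in only one way. Therefore disjoint segments $I$ have disjoint images $k$ steps upward, and likewise $k$ steps downward.

\textbf{Flaring:} The endpoints of $I$ trace two paths over a geodesic of $T$ of length about $2k$. Their steps are uniformly bounded, so they are uniform quasigeodesics of $X$. Suppose that both extreme images of $I$ have length at most $20l$, and that $k$ is large compared to $l$. By thinness of quadrilaterals, the midpoints of the two paths are uniformly close. This bounds the length of $I$ independently of $l$ and $k$. Choose $l$ larger than this bound, then $k$, and then $\rho$. Now each $I$ has an extreme image of length greater than $20l$.

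\textbf{Conclusion:} Take a maximal collection of $\rho$-deep edges with disjoint segments $I$, and let $t$ be its size. There are at most $5lt$ $\rho$-deep edges. The long images lie in $F$ and cover each point at most twice, so $20lt\le2|F|$. Thus at most $|F|/2$ edges are $\rho$-deep.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:green}]
Let $P(\ep,\ep')=\mu(\ep,\ep')/\sqrt{n(\ep)n(\ep')}$, and let $P_0$ be the restriction of this matrix to $L_0$. By~\eqref{eq:nested}, all edges of a chain from $\ep$ to $\ep'$ lie in $L$. So the total weight of those of length $m$ is $P^{m-1}(\ep,\ep')$, up to a bounded factor.

Let $g:L_0\to\mathbb R$ be finitely supported, and let $f=\sqrt n\,g$. Then~\eqref{eq:stochastic} gives
$$\|f\|^2-\langle P_0f,f\rangle\ \ge\ \frac12\sum_{\ep,\ep'\in L_0}\mu(\ep,\ep')\big(g(\ep)-g(\ep')\big)^2+\frac12\sum_{\ep\text{ leaky}}g(\ep)^2.$$
Apply Lemma~\ref{lem:isoperimetric} to the superlevel sets of $g^2$ and use the Cauchy--Schwarz inequality, as in the discrete Cheeger inequality~\cite{Dodziuk}. This bounds the right side below by $(1-\theta)\|f\|^2$, for a uniform $\theta<1$. Since $P_0$ has nonnegative entries, $|\langle P_0f,f\rangle|\le\theta\|f\|^2$ for all complex $f\in\ell^2(L_0)$. Choose $\lambda>1$ with $\lambda\theta<1$. The spectral radius of $P_0$ is at most $\theta$, so $\sum_j\lambda^jP_0^j=(I-\lambda P_0)^{-1}$, and this operator has norm at most $(1-\lambda\theta)^{-1}$.

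Together with~\eqref{eq:stochastic}, this bounds by a uniform $C_1$ the sum of $\lambda^{|\alpha|}w(\alpha)$ over chains with given first and last edges and no central edge in between. Now cut an arbitrary chain at its central edges. By~\eqref{eq:nested}, these are distinct, and their order is determined by the set that they form. If $L$ has $j$ central edges, summing over the possible sets gives the bound $C_2(1+C_2)^j$ for a uniform $C_2$. Finally, $j$ is at most a constant multiple of $\kappa(x,y)$.
\end{proof}

\section{Quasiconvex walls}\label{sec:walls}
By Lemma~\ref{lem:central}.(2), we can fix $B_0\ge B$ such that $d(a,b)\le B_0$ in Lemma~\ref{lem:passage} whenever $x,y$ lie on a leaf of $G$. A chain is \emph{tight} if $d(\ep_i,\ep_{i+1})\le B_0$ for all $i$.

\subsection{Joining pieces}
\begin{cons}[Sheets]\label{cons:sheets}
Choose representatives $R$ of the $G$-orbits of pieces. Let $Q_R$ be the group of the tunnel, or the trivial group for a vertex piece. As $Q_R$ is residually finite, it has a finite-index normal subgroup $Q'_R$ such that distinct exits within $B_0$ of each other lie in distinct $Q'_R$-orbits.

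Let $N$ be a multiple of all these indices. For each $R$, take $N/[Q_R:Q'_R]$ \emph{nodes}, each with one \emph{slot} for each $Q'_R$-orbit of exits of $R$. There are $Nn(\ep)$ slots whose exits lie in the $G$-orbit of $\ep$. For each pair of orbits $\{G\ep,G\bar\ep\}$, choose a bijection between the two sets of slots, uniformly and independently. The nodes and the matched pairs form a finite graph $W$.

Regard a component of $W$ as a graph of groups, with vertex groups $Q'_R$ and trivial edge groups. Its fundamental group $Q$ is free of finite rank. Its Bass--Serre tree develops into $X$, equivariantly for a homomorphism $Q\to G$: each vertex goes to a piece, and the edges at that vertex go bijectively to its exits. The translates of these developed trees, indexed by the sets $G/Q$, are the \emph{sheets}. Geodesics of a sheet are chains. So distinct vertices have disjoint supports, and $Q\to G$ is injective.

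A \emph{placement} of a piece $gR$ is a node of type $R$ together with an element of $gQ_R/Q'_R$. It assigns a slot to each exit and determines a sheet containing the piece. Each piece has $N$ placements, and so lies in exactly $N$ sheets. By the choice of $Q'_R$, a tight chain in a sheet maps to an immersed path in $W$.
\end{cons}

\begin{lem}\label{lem:sides}
For each sheet there is a function $f:X^0\to\{0,1\}$, invariant under the group of the sheet, with $\delta f=\sum z_R$, summed over the pieces of the sheet.
\end{lem}

\begin{proof}
Each $z_R$ is supported on edges with both ends in $S_R$, and these supports are disjoint. By~\eqref{eq:square}, the sum vanishes on all cycles, so it equals $\delta f$ for some $f:X^0\to\Z$.

Define $f_R:S_R\to\{0,1\}$ by $f_R(y^-)=0$ and $f_R(y^+)=1$ for active $y$, and by $f_R=u$ on $S_R\cap X_v$ for a tunnel piece. Each monochromatic component of a collar meets $K$. So $S_R$ is connected by edges of $X_v$ and active rungs, on which $\delta f=z_R=\delta f_R$. Thus $f-f_R$ is constant on $S_R$. Suppose that $R,R'$ are joined along the edge from $y$ to $y'$. The edge from $y^-$ to $y'^-$ lies in no single support, so $f(y^-)=f(y'^-)$, and the two constants agree. We may therefore assume that $f=f_R$ on every support. Since $\delta f$ vanishes elsewhere, $f$ takes no other values and is invariant.
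\end{proof}

\subsection{Excluding distorted chains}
\begin{lem}\label{lem:count}
There exist $\eta>0$ and $C$ such that the $G$-orbits of chains of length $m$ with $d_\Gamma(\ep_1,\ep_m)<\eta m$ have total weight at most $C\lambda^{-m/2}$.
\end{lem}

\begin{proof}
There are at most $C_1^{\eta m+1}$ orbits of such pairs $\ep_1,\ep_m$. Let $x$ be the initial vertex of $\ep_1$, and let $y$ be the terminal vertex of $\ep_m$. If a chain joins the two edges, they lie in $L(x,y)$. By Proposition~\ref{prop:green} and Lemma~\ref{lem:central}.(2), the chains of length $m$ joining them have total weight at most $C_2^{\eta m+1}\lambda^{-m}$. Neither $C_1$ nor $C_2$ depends on $\eta$, so it suffices to take $\eta$ small.
\end{proof}

A \emph{prescription} $E$ is the event that $|E|$ specified pairs of slots are matched. Given $m_0\le m_1$, a prescription is \emph{bad} if it describes either a cycle of length at most $2m_1$ in $W$, or an embedded path that is the image of a tight chain of length $m\in[m_0,m_1]$ with $d_\Gamma(\ep_1,\ep_m)<\eta m$. We call $W$ \emph{good} if no bad prescription occurs.

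\begin{lem}\label{lem:LLL}
For each sufficiently small $\tau>0$ there exists $m_0$ such that, for each $m_1$ and all sufficiently large $N$, the graph $W$ is good with positive probability, and each prescription $E$ satisfies
$$\PP(E\mid W\text{ is good})\le e^{\tau|E|}\,\PP(E).$$
\end{lem}

\begin{proof}
Let $E$ be a prescription. Let $\mathcal E$ be the event that no member of some family of prescriptions occurs, where no member shares a slot with $E$. Then $\PP(E\mid\mathcal E)\le\PP(E)$, by the argument of~\cite{LuSzekely}. Indeed, let $E'$ be another prescription with the same source slots. A suitable permutation of the target slots of $E$ and $E'$ maps $E\cap\mathcal E$ injectively to $E'\cap\mathcal E$, because each new pair uses a slot of $E$. Now sum over $E'$.

The lopsided local lemma~\cite{ErdosSpencer} therefore applies. Suppose that numbers $p_A\in[0,1)$ satisfy $\PP(A)\le p_A\prod(1-p_{A'})$ for each bad $A$, the product being over the bad $A'$ that share a slot with $A$. Then $W$ is good with positive probability. The proof of the local lemma also gives $\PP(E\mid\text{good})\le\PP(E)/\prod(1-p_{A'})$, the product being over the bad $A'$ that share a slot with $E$. We take $p_A=e^{\tau|A|}\PP(A)$. Since $E$ uses $2|E|$ slots, and $1-p\ge e^{-2p}$ for $p\le\frac12$, it suffices to show that for each slot
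\begin{equation}\label{eq:slot}
\sum_{A\text{ bad, using the slot}}p_A\le\tau/4.
\end{equation}

An embedded path that is the image of a chain $\alpha$ of length $m$ is specified by placements of its $m+1$ pieces. It has probability $(1+o(1))N^{-m}w(\alpha)$ as $N\to\infty$. A given slot can occur in $2m$ positions, and it then determines one of the placements. By Lemma~\ref{lem:count}, bad paths contribute at most $(1+o(1))\sum_{m\ge m_0}2mCe^{\tau m}\lambda^{-m/2}$ to~\eqref{eq:slot}. If $e^\tau<\lambda^{1/2}$, this is less than $\tau/8$ for a suitable $m_0$ and large $N$. There are $O(N^{j-1})$ cycles of length $j$ through the slot, each of probability $O(N^{-j})$. So, for fixed $m_1$, cycles contribute $O(1/N)$.
\end{proof}

\begin{prop}\label{prop:quasiconvex}
Let $m_1$ be sufficiently large in terms of $m_0$, and let $W$ be good. Then tight chains in sheets are quasigeodesics of $\Gamma$, with constants depending only on $m_0$. For each sheet, with group $Q$ and function $f$, the pair $(Q,f)$ is a wall of $G$.
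\end{prop}

\begin{proof}
A tight chain of length at most $m_1$ in a sheet embeds in $W$, by the bound on girth. So each tight chain in a sheet has bounded steps and satisfies $d_\Gamma(\ep_i,\ep_j)\ge\eta(|i-j|-m_0)$ for $|i-j|<m_1$. The local-to-global principle~\cite[Ch.~3, Thm.~1.4]{CDP} gives the first assertion.

The group $Q$ acts cocompactly on the union $S$ of the supports of the pieces of the sheet, and $S$ contains the ends of all bichromatic edges. It remains to prove that $Q$ is quasiconvex in $\Gamma$. This is clear if the sheet has one piece. Otherwise, consider any chain in the sheet, and let $x,y$ be the initial vertex of its first edge and the terminal vertex of its last edge. Whenever $d(\ep_i,\ep_{i+1})>B_0$, Lemma~\ref{lem:passage} joins these edges by a path that stays near $S$ and near a geodesic $[x,y]$ of $\Gamma$. The remaining subchains are tight, so they are uniform quasigeodesics with ends near $[x,y]$. We obtain a coarse path from $x$ to $y$ in a uniform neighborhood of both $S$ and $[x,y]$. Hence $[x,y]$ lies in a uniform neighborhood of $S$.
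\end{proof}

\begin{rem}[Comparison with the Hagen--Wise walls]\label{rem:HW}
In~\cite[Sec.~3]{HWgeneral}, each primary bust carries two copies of a tunnel. The proof of quasiconvexity needs that no wall contains both copies at one lift of a bust, since two knockout approximations would then abut. When a tunnel has many leaves, it appears to us that the two copies are connected through other nuclei and tunnels of a knockout, and we do not see how to exclude this. Here, all the points where a tunnel meets an edge tree are kept in one collar, and Lemma~\ref{lem:shadows} rules out such connections.
\end{rem}

\section{Cutting leaves}\label{sec:cutting}
\begin{prop}\label{prop:enough}
The group $G$ has enough walls.
\end{prop}

Fix a leaf $\gamma\subset X$ of $G$. In this section, cochains are taken modulo $2$. Call $\ep$ \emph{proper} if $\Sh(\ep)$ does not contain all vertices of $\gamma$, and call a piece \emph{proper} if all its exits are. An exit is \emph{relevant} if its shadow meets $\gamma$. By the choice of $B_0$, the relevant exits of a piece $R$ and the points of $S_R\cap\gamma$ all lie within $B_0$ of each other. In particular, there are finitely many of them, and $z_R(\gamma)$ is defined.

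Let $\Xi(\ep)$ be the set of chains with first edge $\ep$ whose last piece has support meeting $\gamma$.

\begin{lem}\label{lem:tail}
If $\ep$ is proper, then the chains in $\Xi(\ep)$ are tight, and for a uniform $C$,
$$\sum_{\alpha\in\Xi(\ep)}\lambda^{|\alpha|/2}w(\alpha)\le C\lambda^{-d(\ep,\gamma)/4B_0}.$$
\end{lem}

\begin{proof}
Choose $x\in\gamma-\Sh(\ep)$, and consider the chains whose last support contains a given $y\in\gamma$. Their edges lie in $L(x,y)$. So they are tight, and $d(\ep,y)\le B_0|\alpha|$. There are boundedly many choices for the last piece. Each determines the last edge, because only one of its exits has $x$ in its shadow. Also, $\kappa(x,y)$ is bounded by Lemma~\ref{lem:central}.(2). By Proposition~\ref{prop:green}, these chains contribute at most $C_1\lambda^{-d(\ep,y)/2B_0}$. Now sum over the vertices $y$ of the geodesic $\gamma$.
\end{proof}

For a proper $\ep$, grow a random tree of pieces as follows. Choose uniformly one of the $n(\ep)$ pieces with exit $\bar\ep$, and repeat independently at each of its other relevant exits. A chain starting with $\ep$ appears, apart from its initial piece, with probability equal to its weight. By Lemma~\ref{lem:tail}, almost surely only finitely many pieces meet $\gamma$. Let $V(\ep)\in\Z/2$ be the sum of $z_R(\gamma)$ over the tree. For a proper piece $R$, let
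$$V_R=z_R(\gamma)+\sum_{\ep\text{ a relevant exit of }R}V(\ep),$$
with independent summands.

\begin{lem}\label{lem:positive}
There is a proper piece $R$ with $\PP(V_R=1)>0$.
\end{lem}

\begin{proof}
Suppose not. Say that $\ep$ \emph{separates} if both $\ep$ and $\bar\ep$ are proper. Every piece with a separating exit is proper, and every relevant exit of a proper piece separates. A sum of independent $\Z/2$-valued variables is almost surely constant only if each summand is. So, for separating $\ep$, the variable $V(\ep)$ is a constant $b(\ep)$. Conditioning on the first piece $R$ of the tree for $\bar\ep$, and using $V_R=0$, gives $b(\bar\ep)=b(\ep)$. Put $b(\ep)=0$ for all other edges. Then every piece $R$ satisfies
$$z_R(\gamma)=\sum_{\ep\text{ an exit of }R}b(\ep),$$
both sides being zero if $R$ is not proper.

If $\ep$ is proper and far from $\gamma$, then by Lemma~\ref{lem:tail} its tree misses $\gamma$ with positive probability, so $b(\ep)=0$. Summing over unoriented edges, we obtain a locally finite cycle $\gamma'=\gamma+\sum b(\ep)\square_\ep$ in a bounded neighborhood $\mathcal N$ of $\gamma$. By~\eqref{eq:square}, $z_R(\gamma')=0$ for every piece $R$. The vertex pieces show that $\gamma'$ contains no rung. So $\gamma'$ is a sum of locally finite cycles $\gamma'_v\subset X_v$.

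Let $U$ be a set of vertices of $\mathcal N$ that contains one end of $\mathcal N$, omits the other, and has finite coboundary $\delta U$ in $\mathcal N$. Then $\delta U(\gamma')=\delta U(\gamma)=1$, so $\delta U(\gamma'_v)=1$ for some $v$. This cycle contains a path joining the two ends of $\mathcal N$. Hence $\gamma$ is at finite Hausdorff distance from a geodesic of $X_v$, which is a leaf of $G_v$. Some tunnel $(Q,\chi)$ cuts this leaf. On all but finitely many vertices of $X_v\cap\mathcal N$, the coloring $\chi$ agrees with the indicator function of $U$ or of its complement. For either piece $R$ of the tunnel we get $z_R(\gamma')=\delta\chi(\gamma'_v)=1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:enough}]
Let $R$ be proper with $p=\PP(V_R=1)>0$. Let $\Xi$ be the set of chains from $R$ to pieces meeting $\gamma$. By Lemma~\ref{lem:tail}, there exists $j$ with
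$$\sum_{\alpha\in\Xi,\ |\alpha|>j}\lambda^{|\alpha|/2}w(\alpha)<p/4.$$
The first $j$ generations of the random tree at $R$ form one of finitely many \emph{patterns}, each with at most $J$ edges, say. Call a pattern \emph{even} if the sum of $z_{R'}(\gamma)$ over its pieces $R'$ is $0$. The even patterns have total probability at most $1-3p/4$.

Choose a small $\tau$ with $e^\tau<\lambda^{1/2}$ and $e^{\tau J}(1-3p/4)+p/4<1$, and let $m_0$ be given by Lemma~\ref{lem:LLL}. For large $m_1$, a chain of $\Xi$ that lies in a sheet of a good $W$ is quasigeodesic in $\Gamma$, by Proposition~\ref{prop:quasiconvex}. It is then quasigeodesic in $X$, so it follows a segment of $\gamma$. By Lemma~\ref{lem:leaf}, its length is at most some $m_2$ that does not depend on $m_1$ or $N$. Take $m_1>\max\{j,m_2\}$.

Fix a placement of $R$, and consider the sheet that it determines in a good $W$. Its pattern, and each of its chains in $\Xi$, embeds in $W$. There are at most $N$ placements for each piece other than $R$. So the prescriptions realizing a given pattern or chain have total probability at most $1+o(1)$ times its probability in the random tree. By Lemma~\ref{lem:LLL}, conditionally on $W$ being good, the probability that the pattern is even or that the sheet contains a chain of $\Xi$ longer than $j$ is at most
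$$(1+o(1))\big(e^{\tau J}(1-3p/4)+p/4\big).$$
For large $N$ this is less than $1$. So some good $W$ has a sheet with $\delta f(\gamma)=1$, and the corresponding wall cuts $\gamma$.
\end{proof}

\section{Cubulating}\label{sec:cubulating}
We use three results about hyperbolic groups.
\begin{enumerate}
\item[(I)] An acylindrical finite graph of hyperbolic groups, with edge groups quasiconvex in the vertex groups, has hyperbolic fundamental group, in which the vertex groups are quasiconvex~\cite{Kapovich}.
\item[(II)] A hyperbolic group that splits over quasiconvex subgroups as a finite graph of virtually compact special groups is virtually compact special~\cite[Thm.~13.3]{WiseBook}. A virtually compact special hyperbolic group is cocompactly cubulated~\cite[Lem.~7.14]{WiseBook}, and its quasiconvex subgroups are virtually compact special~\cite{HaglundWise}.
\item[(III)] If a hyperbolic group acts cocompactly on a CAT(0) cube complex with quasiconvex hyperplane stabilizers, then the cell stabilizers are quasiconvex. If they are virtually compact special, then so is the group~\cite[Thms.~A and~D]{GrovesManning}.
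\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thmi:main}]
Take $\Gamma=G\ne1$. By induction on the hierarchy, the vertex groups are virtually compact special. By Proposition~\ref{prop:enough}, applied upward from the trivial groups, they have enough walls. So Section~\ref{sec:walls} provides a good $W$ whose sheets are walls.

\textbf{The cube complex:} The functions $f$ of the sheets define a wallspace on $X^0$ with finitely many orbits of walls. Each wall stabilizer is quasiconvex and acts cocompactly on the bichromatic edges. So $G$ acts cocompactly on the dual CAT(0) cube complex~\cite{Sageev,HruskaWise}. By~(III), each cell stabilizer $P$ is quasiconvex, and it suffices to prove that $P$ is virtually compact special.

\textbf{A height function:} The cochains of the two pieces of a tunnel add up to the sum of the rungs over its collars. Each piece lies in $N$ sheets. So $\sum\delta f$, summed over all sheets, is $G$-invariant, vanishes on vertex spaces, and is positive on rungs. It is therefore the coboundary of a function $h:T^0\to\Z$, viewed on $X^0$, that increases along each directed edge. There is a homomorphism $\phi:G\to\Z$ with $h(gx)=h(x)+\phi(g)$. Since each $f$ takes values in $\{0,1\}$, at least $k|\phi(g)|$ sheets separate $x$ from $g^kx$. So $g$ has unbounded orbits in the cube complex when $\phi(g)\ne0$, and hence $P\le\ker\phi$.

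\textbf{Bounded height:} As $P$ is finitely generated, it preserves a subtree on which $h$ takes values in a bounded interval. Let $T_0$ be the maximal subtree containing it with values in this interval, and let $G_0$ be the stabilizer of $T_0$ in $\ker\phi$. Then $P\le G_0$, and $G_0$ acts cocompactly on $T_0$ with stabilizers $G_v$ and $G_e$.

This action is acylindrical. Indeed, directed paths in $T_0$ have bounded length, so a long geodesic contains many pairs of consecutive edges that are siblings. Suppose that it is fixed by $a\ne1$. By Remark~\ref{rem:overlap}, if it is long enough, then some $g\in G$ carries one such ordered pair to a later one, and so acts hyperbolically on $T$. The stabilizers of both pairs are cyclic and contain $a$, so $g$ commensurates $\langle a\rangle$. As $G$ is hyperbolic, a power of $g$ lies in $\langle a\rangle$, which is impossible since $a$ is elliptic.

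By~(I) and~(II), $G_0$ is hyperbolic and virtually compact special. The subgroup $P$ is undistorted in $G$, hence in $G_0$, so $P$ is virtually compact special. Thus $G$ is virtually compact special. It is cocompactly cubulated by~(II), and the action is free because $G$ is torsion-free.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cori:examples}]
In each case we exhibit a cyclonormal free hierarchy.

(1) A finite-rank free group is a graph of trivial groups, and its finitely generated subgroups are quasiconvex.

(2) By~\cite{BieriStrebel}, $G=F*_{A^t=B}$, where $F,A,B$ are finitely generated subgroups of the kernel, and so are free. Choose such a splitting with $\rk A$ minimal. If $A\le A_1\le F$ with $A_1$ finitely generated, then $G$ is also an HNN extension of $F*_BA_1^t$ along $A_1$, and this vertex group again lies in the kernel. So $\rk A_1\ge\rk A$, which says that $A$ is compressed in $F$. By a theorem of Jaikin-Zapirain~\cite{Jaikin}, compressed subgroups of free groups are strongly inert. In particular, writing $\overline{\rk}=\max\{\rk-1,0\}$, we have
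$$\sum_{AgA\,\in\,A\backslash F/A}\overline{\rk}\,(A\cap A^g)\le\overline{\rk}\,A.$$
The trivial double coset accounts for the whole right side, so $A$ is cyclonormal. The same holds for $B$, and we are in case~(1).

(3) The Magnus hierarchy expresses $G$ as an iterated HNN extension of torsion-free one-relator groups along Magnus subgroups, ending in a free group~\cite{LintonHierarchies}. The vertex groups are finitely presented subgroups of a hyperbolic group of cohomological dimension at most $2$, so they are hyperbolic~\cite{Gersten}. Magnus subgroups are free by the Freiheitssatz, cyclonormal by~\cite{Bagherzadeh}, and quasiconvex in hyperbolic one-relator groups by~\cite[Thm.~4.7]{LintonHyperbolic}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Agol} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. 18 (2013).
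\bibitem{Bagherzadeh} G.~H. Bagherzadeh, \emph{Commutativity in one-relator groups}, J. London Math. Soc. 13 (1976).
\bibitem{BestvinaFeighn} M.~Bestvina and M.~Feighn, \emph{A combination theorem for negatively curved groups}, J. Differential Geom. 35 (1992).
\bibitem{BieriStrebel} R.~Bieri and R.~Strebel, \emph{Almost finitely presented soluble groups}, Comment. Math. Helv. 53 (1978).
\bibitem{CLR} D.~Cooper, D.~D. Long and A.~W. Reid, \emph{Bundles and finite foliations}, Invent. Math. 118 (1994).
\bibitem{CDP} M.~Coornaert, T.~Delzant and A.~Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.
\bibitem{DKM} F.~Dahmani, S.~Krishna M~S and J.~P. Mutanguha, \emph{Hyperbolic hyperbolic-by-cyclic groups are cubulable}, arXiv:2306.15054.
\bibitem{Dodziuk} J.~Dodziuk, \emph{Difference equations, isoperimetric inequality and transience of certain random walks}, Trans. Amer. Math. Soc. 284 (1984).
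\bibitem{Dufour} G.~Dufour, \emph{Cubulations de vari\'et\'es hyperboliques compactes}, thesis, Universit\'e Paris-Sud, 2012.
\bibitem{ErdosSpencer} P.~Erd\H{o}s and J.~Spencer, \emph{Lopsided Lov\'asz local lemma and Latin transversals}, Discrete Appl. Math. 30 (1991).
\bibitem{Gaboriau} D.~Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. IH\'ES 95 (2002).
\bibitem{Gersten} S.~M. Gersten, \emph{Subgroups of word hyperbolic groups in dimension 2}, J. London Math. Soc. 54 (1996).
\bibitem{GrovesManning} D.~Groves and J.~F. Manning, \emph{Hyperbolic groups acting improperly}, Geom. Topol. 27 (2023).
\bibitem{HWgeneral} M.~F. Hagen and D.~T. Wise, \emph{Cubulating hyperbolic free-by-cyclic groups: the general case}, Geom. Funct. Anal. 25 (2015); arXiv:1406.3292.
\bibitem{HWirreducible} M.~F. Hagen and D.~T. Wise, \emph{Cubulating hyperbolic free-by-cyclic groups: the irreducible case}, Duke Math. J. 165 (2016).
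\bibitem{HaglundWise} F.~Haglund and D.~T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).
\bibitem{HruskaWise} G.~C. Hruska and D.~T. Wise, \emph{Finiteness properties of cubulated groups}, Compos. Math. 150 (2014).
\bibitem{HsuWise} T.~Hsu and D.~T. Wise, \emph{Cubulating malnormal amalgams}, Invent. Math. 199 (2015).
\bibitem{Jaikin} A.~Jaikin-Zapirain, \emph{Free groups are $L^2$-subgroup rigid}, preprint, 2024.
\bibitem{Kapovich} I.~Kapovich, \emph{The combination theorem and quasiconvexity}, Internat. J. Algebra Comput. 11 (2001).
\bibitem{Kesten} H.~Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. 92 (1959).
\bibitem{KielakLinton} D.~Kielak and M.~Linton, \emph{Virtually free-by-cyclic groups}, Geom. Funct. Anal. 34 (2024).
\bibitem{LintonHierarchies} M.~Linton, \emph{One-relator hierarchies}, Duke Math. J. 174 (2025).
\bibitem{LintonHyperbolic} M.~Linton, \emph{Hyperbolic one-relator groups}, Canad. J. Math. (2026).
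\bibitem{LintonEmbedding} M.~Linton, \emph{Embedding finitely generated free-by-cyclic groups in \{finitely generated free\}-by-cyclic groups}, 2026.
\bibitem{LuSzekely} L.~Lu and L.~Sz\'ekely, \emph{Using Lov\'asz local lemma in the space of random injections}, Electron. J. Combin. 14 (2007).
\bibitem{Masters} J.~D. Masters, \emph{Thick surfaces in hyperbolic 3-manifold bundles}, Geom. Dedicata 119 (2006).
\bibitem{Mitra} M.~Mitra, \emph{Cannon--Thurston maps for trees of hyperbolic metric spaces}, J. Differential Geom. 48 (1998).
\bibitem{OpenAI} OpenAI, \emph{Virtual compact specialness of hyperbolic one-relator groups}, preprint, September 2026, \texttt{github.com/openai/math}.
\bibitem{Sageev} M.~Sageev, \emph{Codimension-1 subgroups and splittings of groups}, J. Algebra 189 (1997).
\bibitem{WiseICM} D.~T. Wise, \emph{The cubical route to understanding groups}, Proceedings of the International Congress of Mathematicians, Seoul, 2014.
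\bibitem{WiseBook} D.~T. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton University Press, 2021.
\end{thebibliography}
\end{document}
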